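\documentclass[10pt, a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{dummy}{dummy}[section]
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{corollary}[dummy]{Corollary}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Co}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\mm}{\mathrm m}
\DeclareMathOperator*{\Res}{Res}

\title{Irrationality of a Normalized Non-critical L-value of an Elliptic Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve of conductor $15$, with imaginary period $2i\omega$ and corresponding quasi-period $2i\eta$. We prove that $L(E,2)$, $\pi\omega$ and $\pi\eta$ are linearly independent over $\Q$, with an effective measure. In particular $L(E,2)/(\pi\omega)$ is irrational. The proof uses Hankel determinants attached to the tails of the hypergeometric series for the Mahler measure of $1+x+1/x+y+1/y$.
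\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Write $\mm(P)$ for the logarithmic Mahler measure of a Laurent polynomial $P$, that is, the mean value of $\log|P|$ on the unit torus. The identity
\begin{equation}\label{RZ}
\mm\Bigl(1+x+\frac1x+y+\frac1y\Bigr)=\frac{15}{4\pi^2}\,L(E,2)=0.251330\dots,
\end{equation}
where $E$ is an elliptic curve of conductor $15$, was predicted by C.~Deninger and D.~Boyd (\cite{Den}, \cite{Boyd}) and proved by M.~Rogers and W.~Zudilin (\cite{RZ}). This paper is about the arithmetic nature of the L-value in~\eqref{RZ}.

Let $E$ be any elliptic curve over $\Q$, given as $y^2=x^3+\dots$ with rational coefficients. Choose a nonzero class $\gamma\in H_1(E(\Co),\Z)$ on which complex conjugation acts by $-1$, and consider the real numbers
\[
\omega=\frac1{2i}\int_\gamma\frac{dx}{y}\,,\qquad \eta=\frac1{2i}\int_\gamma\frac{x\,dx}{y}\,.
\]
The critical L-values of $E$ are governed by its periods. For example, for a negative fundamental discriminant $D$ prime to the conductor, the theory of modular symbols (\cite{Man}) gives
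\begin{equation}\label{crit}
\sqrt{|D|}\;L(E,\chi_D,1)\in\Q\,\omega\,.
\end{equation}
The point $s=2$ is not critical. By Beilinson's theorem (\cite{Bei}) the value $L(E,2)$ is expressed by the regulator of an element of $K_2(E)$. Grothendieck's period conjecture (see \cite{And}), applied to the corresponding mixed motive, then predicts that there is no formula like~\eqref{crit} at this point. The linear case of this folklore expectation reads as follows.

\vskip0.4cm
{\bf Conjecture.} \emph{For every elliptic curve $E$ over $\Q$ the numbers $L(E,2)$, $\pi\omega$, $\pi\eta$ are linearly independent over $\Q$.}
\vskip0.4cm

To our knowledge this has not been proved for any curve. We do not even know of a curve for which the quotient $L(E,2)/(\pi\omega)$, an elliptic counterpart of $\zeta(3)/\pi^2$, has been shown to be irrational.

The curves of conductor $15$ form one isogeny class and have no complex multiplication. We use the model $y^2=x(x+1)(x+16)$, for which one can take, up to signs,
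\begin{equation}\label{periods}
\begin{aligned}
\omega&=\int_0^1\frac{dx}{\sqrt{x(1-x)(16-x)}}=0.7981\dots,\\
\eta&=\int_0^1\frac{x\,dx}{\sqrt{x(1-x)(16-x)}}=0.4022\dots.
\end{aligned}
\end{equation}
We prove the conjecture for these curves in a quantitative form.

\vskip0.4cm
{\bf Theorem.} \emph{Let $E$ have conductor $15$. Then $L(E,2)$, $\pi\omega$, $\pi\eta$ are linearly independent over $\Q$. More precisely, there is an effective constant $C>0$ such that
\[
\bigl|\,n_0L(E,2)+n_1\pi\omega+n_2\pi\eta\,\bigr|\;\ge\;C\,\max(|n_0|,|n_1|,|n_2|)^{-143}
\]
for all nonzero $(n_0,n_1,n_2)\in\Z^3$. In particular
\[
\frac{L(E,2)}{\pi\omega}=0.263812\dots
\]
is irrational and is not a Liouville number.}
\vskip0.4cm

The new information concerns $n_0\neq0$, since $\omega/\pi$ and $\eta/\pi$ are algebraically independent by a theorem of G.~Chudnovsky (\cite{Ch}). Through~\eqref{RZ} our three numbers become the values of three hypergeometric G-functions at the point $1/16$. For values of this kind at $1/q$ with $|q|$ large, linear independence is the subject of the classical theory of G-functions (\cite{Gal}) and of explicit Pad\'e constructions (see \cite{DHK} and the references there). Here the point is dictated by the L-value, and we know of no criterion of that type which reaches it. The theorem of S.~Fischler and T.~Rivoal (\cite{FR}) applies at every nonzero algebraic point of the disc of convergence, but it bounds the dimension of a growing family of values and does not single out any of them. Our proof works at $1/q$ for every nonzero multiple $q$ of $16$ (Theorem~\ref{Thm}).

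We use the determinant method by which A.~Fauzan recently proved that $\zeta(5)$ is irrational (\cite{Fau}), and which was developed further by L.~Lai (\cite{Lai}) and M.~Davidson (\cite{Dav}). Its precursors include W.~Zudilin's use of Hankel determinants (\cite{Zud}) and M.~Pr\'evost's Pad\'e approximation of the tails of a series (\cite{Pr}). From these works we take the shape of the determinant, its archimedean estimate by Heine's formula and orthogonal polynomials, and the idea of grouping poles by residue classes modulo a prime. In the case of zeta values the moments which enter the determinant are given by Bernoulli numbers. Ours are defined only through a non-homogeneous difference equation, and we control them by iterating this equation forwards at the real place and backwards at the finite places. The backward series converges $2$-adically, and the large power of $2$ which results is what makes the estimates sufficient.

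We do not prove that $L(E,2)$ itself, or the Mahler measure~\eqref{RZ}, is irrational. The obstacle is indicated at the end of the paper.

\medskip

In Section~\ref{sec:hyp} we pass from the Mahler measure and the periods to hypergeometric series. In Section~\ref{sec:de} we attach determinants to a linear form in these series and show that sufficiently many of them are nonzero. Section~\ref{sec:res} expresses their entries as sums of residues, over the reals and over the $p$-adic numbers. The estimates are carried out in Section~\ref{sec:proofs}, and the Theorem is deduced in Section~\ref{sec:L}.

\section{The Mahler Measure and Hypergeometric Series}\label{sec:hyp}

Throughout the paper $q$ is a fixed nonzero integer divisible by $16$. Put
\[
w_k=\binom{2k}{k}^2(16q)^{-k}
\]
and
\[
F_0=\sum_{k=0}^\infty\frac{w_k}{2k+1}\,,\qquad F_1=\sum_{k=0}^\infty w_k\,,\qquad F_2=\sum_{k=0}^\infty k\,w_k\,.
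\]
The identities below are known (for the series expansion of the Mahler measure see \cite{KO}). We recall how they follow from~\eqref{RZ}.

\begin{proposition}\label{ident}
For $q=16$ one has
\[
L(E,2)=\frac{\pi^2}{15}F_0\,,\qquad \omega=\frac\pi4F_1\,,\qquad \eta=\frac\pi4\,(F_1-30F_2)\,.
\]
\end{proposition}

\begin{proof}
The substitution $(x,y)=(uv,u/v)$ turns the polynomial in~\eqref{RZ} into $1+(u+1/u)(v+1/v)$. Let $|u+1/u|=2t$. By Jensen's formula the mean value in $v$ is $\log 2t$ if $t\ge1/4$, and $\log2t+\operatorname{arcosh}(1/4t)$ otherwise. Since $\mm(u+1/u)=0$, the Mahler measure equals
\[
\frac2\pi\int_0^{1/4}\operatorname{arcosh}\Bigl(\frac1{4t}\Bigr)\frac{dt}{\sqrt{1-t^2}}\,.
\]
We expand $(1-t^2)^{-1/2}$ and use
\[
\int_0^1t^{2k}\operatorname{arcosh}\frac1t\,dt=\frac1{2k+1}\int_0^1\frac{t^{2k}\,dt}{\sqrt{1-t^2}}=\frac{\pi}{2(2k+1)}\binom{2k}k4^{-k}.
\]
The result is $F_0/4$, and~\eqref{RZ} gives the first formula.

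Expanding $(16-x)^{-1/2}$ in~\eqref{periods} gives $\omega=\frac\pi4F_1$ and $\eta=\frac\pi4\sum w_k\frac{2k+1}{2k+2}$. It remains to sum the relation
\[
32(k+1)w_{k+1}=\Bigl(2k+1-\frac{2k+1}{2k+2}\Bigr)w_k
\]
over $k\ge0$.
\end{proof}

We will prove the following statement.

\begin{theorem}\label{Thm}
There are effective constants $C,\kappa>0$, depending only on $q$, such that
\[
|aF_0+bF_1+cF_2|\;\ge\;C\,\max(|a|,|b|,|c|)^{-\kappa}
\]
for all nonzero $(a,b,c)\in\Z^3$. For $q=16$ one can take $\kappa=143$.
\end{theorem}

\section{A Non-homogeneous Difference Equation}\label{sec:de}

Fix a nonzero triple $(a,b,c)\in\Z^3$ and let
\[
H=\max(|a|,|b|,|c|)\,,\qquad r(s)=\frac a{2s+1}+b+cs\,,\qquad \Lambda=\sum_{k=0}^\infty w_k\,r(k)\,.
\]
Thus $\Lambda$ is the linear form in Theorem~\ref{Thm}. All implied constants below are effective and depend only on $q$. We write
\[
(s)_m=s(s+1)\cdots(s+m-1)\,,\qquad [s]_m=s(s-1)\cdots(s-m+1)\,.
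\]

One has $w_{k+1}=\rho(k)w_k$ with
\[
\rho(s)=\frac{(s+\frac12)^2}{q\,(s+1)^2}\,.
\]
Consider the equation
\begin{equation}\label{de}
f(s)-\rho(s)f(s+1)=r(s)\,.
\end{equation}
On the nonnegative integers it is satisfied by the rational numbers
\begin{equation}\label{uj}
u_j=-\frac1{w_j}\sum_{k=0}^{j-1}w_k\,r(k)\,.
\end{equation}
It also has a formal solution at infinity. Indeed, the operator $f(s)\mapsto qf(s)-q\rho(s)f(s+1)$ sends $s^n$ to $(q-1)s^n$ plus terms of lower degree with coefficients in $\Z[\frac12]$. Hence~\eqref{de} has a solution
\[
\Phi(s)=\Phi_1s+\Phi_0+\Phi_{-1}s^{-1}+\dots,\qquad (q-1)^{2-n}\,\Phi_n\in\Z[\tfrac12]\,,
\]
and this is its only solution in $K((1/s))$ for any field $K$ of characteristic $0$.

For a Laurent series $f$ in $1/s$ let $\langle f\rangle$ be the coefficient of $s^{-1}$. When $f$ is a rational function, $\langle f\rangle$ is the sum of its residues at all finite points. If the finite poles of a rational function $R$ are simple and lie at nonnegative integers, we put
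\begin{equation}\label{Ldef}
\cL(R)=\langle R\,\Phi\rangle-\sum_{j\ge0}u_j\Res_{s=j}R\,.
\end{equation}
Our main object is the rational number
\[
\Delta_N=\det\Bigl(\cL\Bigl(\frac{s^{i+j}}{[s]_N}\Bigr)\Bigr)_{0\le i,j<N}.
\]
It is the determinant of the bilinear form $\cL(PQ/[s]_N)$ on polynomials of degree less than $N$. In each of the two arguments it can be computed in any basis of monic polynomials of degrees $0,\dots,N-1$.

\begin{proposition}\label{nonzero}
For every $n\ge1$ there is an $N$ with $n\le N\le2n+4$ and $\Delta_N\ne0$.
\end{proposition}

The proof is a zero estimate of the kind usual in Pad\'e approximation. A difference relation serves a similar purpose in \cite[\S2.5]{Dav}.

\begin{proof}
Suppose that $\Delta_N=0$ for $n\le N\le M=2n+4$. For each such $N$ choose $Q_N\neq0$ of degree less than $N$ in the kernel of the bilinear form. Write $Q_N\Phi=P_N+\varepsilon_N$, where $P_N$ is a polynomial and $\deg\varepsilon_N\le-1$. Pairing $Q_N$ with $[s]_N/(s-j)$ gives
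\begin{equation}\label{interp}
0=\cL\Bigl(\frac{Q_N}{s-j}\Bigr)=P_N(j)-u_jQ_N(j)\,,\qquad 0\le j<N\,.
\end{equation}
For $N<M$ the polynomial
\[
P_NQ_{N+1}-P_{N+1}Q_N=Q_N\varepsilon_{N+1}-Q_{N+1}\varepsilon_N
\]
has degree less than $N$ and vanishes at $0,\dots,N-1$, so it is zero. Therefore all the fractions $P_N/Q_N$ are equal to one reduced fraction $P/Q$, and $\deg Q\le n-1$.

Write $Q_M=GQ$ and $P_M=GP$ with a polynomial $G$ of degree $g$. Then $\varepsilon=Q\Phi-P=\varepsilon_M/G$ has degree at most $-1-g$. Consider the polynomial
\[
Z(s)=(2s+1)(s+1)^2\bigl(P(s)Q(s+1)-\rho(s)P(s+1)Q(s)-r(s)Q(s)Q(s+1)\bigr).
\]
Since $\Phi$ satisfies~\eqref{de}, the last factor equals $\rho(s)\varepsilon(s+1)Q(s)-\varepsilon(s)Q(s+1)$. Hence $\deg Z\le n+1-g$. Since the $u_j$ also satisfy~\eqref{de}, formula~\eqref{interp} shows that $Z(j)=0$ whenever $0\le j\le M-2$ and $G(j)G(j+1)\ne0$. This gives at least $2n+3-2g$ zeros. If $Z$ were nonzero we would have both $g\le n+1$ and $2n+3-2g\le n+1-g$, which is impossible. So $Z=0$, and $f=P/Q$ is a rational solution of~\eqref{de}.

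We show that no such solution exists. Suppose that $f$ has finite poles. One with the largest real part is a pole of $r$ or of $\rho$, so all of them have negative real part. Let $s_0$ be one with the smallest real part. At $s_0-1$ the functions $f$, $r$ and $1/\rho$ are regular, so $f$ is regular at $s_0$ by~\eqref{de}, a contradiction. Thus $f$ is a polynomial, and $f\ne0$ because $r\ne0$. As $\rho(s)f(s+1)=f(s)-r(s)$ is regular at $-1$, we get $\deg f\ge2$. But $f=\Phi$ by uniqueness, and $\deg\Phi\le1$.
\end{proof}

\section{Computation of $\cL$ via Residues}\label{sec:res}

Iterating~\eqref{de} forwards leads to the series
\begin{equation}\label{forward}
\varphi(s)=\sum_{m=0}^\infty A_m(s)\,r(s+m)\,,\qquad A_m(s)=\prod_{i=0}^{m-1}\rho(s+i)=\frac{(s+\frac12)_m^2}{q^m\,(s+1)_m^2}\,.
\end{equation}
Its values at the nonnegative integers are the normalized tails of the series for $\Lambda$:
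\begin{equation}\label{tails}
\varphi(j)=u_j+\frac{\Lambda}{w_j}\,.
\end{equation}
We use it to show that for small $\Lambda$ the functional $\cL$ is close to integration against a rapidly decreasing signed measure. Put $\theta=|q|^{-1/2}$.

\begin{proposition}\label{real}
There are real numbers $\mu_l\ll H\,l\,\theta^l$, $l\ge1$, such that for every $N\geq 1$ and every $R=P/[s]_N$, with $P$ a real polynomial,
\[
\Bigl|\cL(R)-\sum_{l=1}^\infty\mu_l\,R\Bigl(-\frac l2\Bigr)\Bigr|\;\ll\;|\Lambda|\sum_{n=-\infty}^{N-1}(1+|n|)\,|q|^{n}\max_{|s-n|=1/4}|R(s)|\,.
\]
\end{proposition}

\begin{proof}
Expand the terms of~\eqref{forward} at infinity. They have degree at most $1$, and the coefficient of a fixed power of $s$ in the $m$th term is $q^{-m}$ times a quantity of polynomial growth in $m$. So the expansions can be summed coefficientwise. The sum satisfies~\eqref{de} and hence equals $\Phi$. Now apply the residue theorem to $R(s)A_m(s)r(s+m)$ and sum over $m$. By~\eqref{Ldef} and~\eqref{tails} we get
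\begin{equation}\label{threesums}
\begin{aligned}
\cL(R)={}&\Lambda\sum_{j=0}^{N-1}\frac1{w_j}\Res_{s=j}R\;+\;\frac a2\sum_{m=0}^\infty\frac{m!^2}{q^m\,(\frac12)_m^2}\,R\Bigl(-m-\frac12\Bigr)\\
&+\sum_{m\ge n\ge1}\;\Res_{s=-n}\;R(s)A_m(s)r(s+m)\,.
\end{aligned}
\end{equation}

In the last sum put $s=t-n$ with $|t|\le1/4$. Then $A_m(s)=A_n(t-n)A_{m-n}(t)$ and
\[
A_n(t-n)=\frac{n^2w_n}{t^2}\,\beta_n(t)\,,\qquad
\beta_n(t)=\prod_{i=1}^n\Bigl(1-\frac t{i-\frac12}\Bigr)^2\;\prod_{i=1}^{n-1}\Bigl(1-\frac ti\Bigr)^{-2}.
\]
On this disc $\beta_n(t)\ll1$ uniformly in $n$, and $|A_k(t)|\le|q|^{-k}$. Hence the double sum converges absolutely, and $\varphi(t)$ is holomorphic and $O(H)$ on the disc. Since $\varphi(0)=\Lambda$, summation over $m$ for a fixed $n$ gives
\[
n^2w_n\Res_{t=0}\frac{R(t-n)\beta_n(t)\varphi(t)}{t^2}
=n^2w_n\Bigl(\varphi'(0)R(-n)+\Lambda\Res_{t=0}\frac{R(t-n)\beta_n(t)}{t^2}\Bigr).
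\]
We take
\[
\mu_{2m+1}=\frac a2\,\frac{m!^2}{q^m(\frac12)_m^2}\,,\qquad \mu_{2n}=n^2w_n\,\varphi'(0)\,.
\]
Both assertions now follow from $|w_n|\asymp|q|^{-n}/(n+1)$ and from Cauchy's inequality for the residues which are multiplied by $\Lambda$.
\end{proof}

For the finite places we iterate~\eqref{de} backwards. Let
\[
W_m(s)=\prod_{i=1}^m\frac1{\rho(s-i)}=q^m\frac{[s]_m^2}{[s-\frac12]_m^2}\,,\qquad V_m(s)=W_m(s)\,r(s-m)\,,
\]
and $\varphi_M=-(V_1+\dots+V_M)$. Define the operator $Tf(s)=W_1(s)f(s-1)$. Equation~\eqref{de} is equivalent to $f=Tf-V_1$, and $TV_m=V_{m+1}$. Therefore
\begin{equation}\label{backward}
\Phi=\varphi_M+T^M\Phi\,.
\end{equation}
The finite poles of $V_m$ lie in $\frac12+\Z$. At an integer $j\ge0$ one has
\begin{equation}\label{Vj}
V_m(j)=\frac{w_{j-m}}{w_j}\,r(j-m)\quad(m\le j)\,,\qquad V_m(j)=0\quad(m>j)\,.
\end{equation}
Comparing with~\eqref{uj} we see that
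\begin{equation}\label{terminate}
\varphi_M(j)=u_j\,,\qquad 0\le j\le M\,.
\end{equation}
Put
\[
\cL_m(R)=\sum_{y\in\frac12+\Z}\;\Res_{s=y}\;R\,V_m\,.
\]

\begin{proposition}\label{padic}
Let $p$ be a prime which does not divide $q-1$. There is a sequence of finite linear combinations of the functionals $\cL_m$, with $p$-integral coefficients, which converges $p$-adically to $\cL$ on every $R\in\Q(s)$ in the domain of $\cL$.
\end{proposition}

\begin{proof}
It is enough to find linear combinations $\psi_n$ of the $V_m$, with $p$-integral coefficients, such that $\psi_n(j)=u_j$ for $0\le j\le n$ and the expansion of $\psi_n$ at infinity tends to $\Phi$ coefficientwise. Indeed, $\deg\psi_n\le1$, so that $\langle R\psi_n\rangle\to\langle R\Phi\rangle$, and for large $n$ the residue theorem gives
\[
\langle R\psi_n\rangle-\sum_ju_j\Res_{s=j}R=\sum_{y\in\frac12+\Z}\Res_{s=y}R\psi_n\,.
\]

Let $p=2$. Put $x=s-\frac12$ and let $\cM=\Z_2((1/x))$. We have
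\[
W_1=\frac q4\Bigl(2+\frac1x\Bigr)^2\in4\cM
\]
and $V_1\in\cM$, so $V_m\in4^{m-1}\cM$. Thus the $\varphi_n$ converge coefficientwise to a solution of~\eqref{de}, which is $\Phi$ by uniqueness. We take $\psi_n=\varphi_n$.

Let $p$ be odd and $\cM=\Z_p((1/s))$. This ring contains $\Phi$ and is stable under $T$. Both $[s]_p$ and $[s-\frac12]_p$ are congruent to $s^p-s$ modulo $p$. Hence for $f\in\cM$
\[
T^pf=W_p(s)f(s-p)\equiv qf\pmod{p\cM}\,.
\]
So $U=(T^p-q)/(1-q)$ maps $\cM$ into $p\cM$. Expand $T^nU^n=\sum_{M\ge n}\gamma_MT^M$ as a polynomial in $T$. The coefficients $\gamma_M$ are $p$-integral and their sum is $1$. Take $\psi_n=\sum\gamma_M\varphi_M$. It has the required values by~\eqref{terminate}, and $\Phi-\psi_n=T^nU^n\Phi\in p^n\cM$ by~\eqref{backward}.
\end{proof}

We will estimate $\cL_m$ by the $p$-adic Cauchy inequality (\cite[Chapter~6]{Rob}). It states that if $\delta\in p^{\Q}$ and a rational function $f$ has no poles on the circle $|s-y|_p=\delta$ in $\Co_p$, then
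\begin{equation}\label{cauchy}
\Bigl|\sum_{|z-y|_p<\delta}\Res_{s=z}f\Bigr|_p\;\le\;\delta\sup_{|s-y|_p=\delta}|f(s)|_p\,.
\end{equation}

\section{Proofs}\label{sec:proofs}

We bound $\Delta_N$ at every place of $\Q$ and apply the product formula. From now on $N\ge2$.

\begin{proof}[Proof of Theorem~\ref{Thm}]
Let $B=2500\,|q|^{3/2}$. Suppose that $N$ is large in terms of $q$ and that
\begin{equation}\label{assume}
\Delta_N\ne0\,,\qquad|\Lambda|\le HB^{-N}.
\end{equation}
Lemmas~\ref{arch} and~\ref{two} below give
\[
\begin{aligned}
\log|\Delta_N|+\log|\Delta_N|_2\;\le\;&N\log H+O(N\log N)\\
&-\Bigl(\log2+\frac94\log3+\frac14\log|q|+\log(1-\theta)\Bigr)N^2.
\end{aligned}
\]
The odd primes $p\le\sqrt{2N}$ include all prime divisors of $q-1$. By Lemma~\ref{small} the sum of $\log|\Delta_N|_p$ over them is at most
\[
\frac14\,N^2\log|q-1|+O(N^{3/2}\log N)\,.
\]
For the remaining primes we use Lemma~\ref{middle} when $p\le2N/3$ and Lemma~\ref{large} when $p>2N/3$. By the prime number theorem their contribution is at most
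\[
\Bigl(\int_0^{2/3}\Bigl(2+\frac x4\Bigr)dx+\int_{2/3}^23\Bigl(1-\frac x2\Bigr)dx+o(1)\Bigr)N^2=\Bigl(\frac{49}{18}+o(1)\Bigr)N^2.
\]
The product formula now gives
\begin{equation}\label{final}
0\le N\log H-(\sigma_q+o(1))N^2,
\end{equation}
where $o(1)$ is effective and independent of $a,b,c$, and
\[
\sigma_q=\log2+\frac94\log3-\frac{49}{18}+\log\bigl(1-|q|^{-1/2}\bigr)-\frac14\log\Bigl(1-\frac1q\Bigr).
\]
The first three terms add up to $0.4428\dots$. Hence
\[
\sigma_q>0.44+\log\frac34-\frac14\log\frac{17}{16}>0.13
\]
for all our $q$, and
\[
\sigma_{16}=3\log3-\frac14\log5-\frac{49}{18}=0.1712\ldots>\frac16\,.
\]

Fix $0<\sigma<\sigma_q$. By~\eqref{final} there is an effective $N_0\ge2$, independent of $a,b,c$, such that~\eqref{assume} is impossible when $N\ge N_0$ and $N>\sigma^{-1}\log H$. Let $n=N_0+\lfloor\sigma^{-1}\log H\rfloor$. By Proposition~\ref{nonzero} we have $\Delta_N\neq0$ for some $N$ between $n$ and $2n+4$. For this $N$ the second condition in~\eqref{assume} must fail, and so
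\[
|\Lambda|>HB^{-2n-4}\ge B^{-2N_0-4}\,H^{1-2\sigma^{-1}\log B}.
\]
For $q=16$ we take $\sigma=1/6$. Then $B=160000<e^{12}$, which gives $\kappa=143$. This proves the theorem, subject to the lemmas which occupy the rest of this section.
\end{proof}

\begin{lemma}\label{arch}
If $|\Lambda|\le HB^{-N}$ then
\[
\log|\Delta_N|\le N\log H+\Bigl(\log2-\frac94\log3-\frac14\log|q|-\log(1-\theta)\Bigr)N^2+O(N\log N)\,.
\]
\end{lemma}

\begin{proof}
On real polynomials of degree less than $N$ consider the Euclidean norm
\[
\|P\|^2=\sum_{l=1}^\infty\frac{l\,\theta^l}{(l/2)_N}\,P\Bigl(-\frac l2\Bigr)^2.
\]
We claim that
\begin{equation}\label{opnorm}
\cL\bigl(PQ/[s]_N\bigr)\ll H\,\|P\|\,\|Q\|\,.
\end{equation}
Apply Proposition~\ref{real} to $R=PQ/[s]_N$. Since $|[-l/2]_N|=(l/2)_N$, the sum $\sum\mu_lR(-l/2)$ satisfies this bound by the Cauchy--Schwarz inequality.

To treat the error term, note that $(l/2)_N\le4^NN!$ for $1\le l\le N$, so that $P(-l/2)^2\le(4/\theta)^NN!\,\|P\|^2$. The Lagrange interpolation polynomials for these $N$ points have absolute values with sum at most
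\[
\frac{2^{N-1}(2|s|+N)^{N-1}}{(N-1)!}\le(2e)^N\Bigl(1+\frac{2|s|}N\Bigr)^N.
\]
On a circle $|s-n|=1/4$, with $n<N$ an integer, one has $|[s]_N|\gg N!\,2^{-N}N^{-3}$, because $\prod_{i=1}^k(i-\frac14)\ge k!/(k+1)$. On such a circle therefore
\[
R(s)\ll N^3\Bigl(\frac{32e^2}\theta\Bigr)^N\Bigl(1+\frac{2|s|}N\Bigr)^{2N}\|P\|\,\|Q\|\,.
\]
The factor $(1+2|s|/N)^{2N}$ is at most $9^N$ if $0\le n<N$, and at most $9^Ne^{4|s|/3}$ if $n<0$. As $e^{4/3}<|q|$, the error term in Proposition~\ref{real} is
\[
\ll|\Lambda|\,N^5\bigl(288\,e^2|q|^{3/2}\bigr)^N\|P\|\,\|Q\|\,.
\]
Since $288e^2<2500$, this proves~\eqref{opnorm}.

Passing to an orthonormal basis, we deduce that $|\Delta_N|\le e^{O(N)}H^N\,\Gamma_N$, where $\Gamma_N$ is the Gram determinant of $1,s,\dots,s^{N-1}$ for our norm. By Heine's formula
\[
\Gamma_N=\sum_{1\le l_1<\dots<l_N}\;\prod_{i<j}\Bigl(\frac{l_j-l_i}2\Bigr)^2\;\prod_{i=1}^N\frac{l_i\,\theta^{l_i}}{(l_i/2)_N}\,.
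\]
Here $l_i\ge i$, so $(l_i/2)_N\ge(i/2)_N$. After this replacement the sum is, up to an explicit factor, the Hankel determinant of the weight $l\,\theta^l$. The monic orthogonal polynomials for this weight are Meixner polynomials in $l-1$, with squared norms $n!\,(n+1)!\,\theta^{n+1}(1-\theta)^{-2n-2}$ (\cite[\S9.10]{KLS}). Hence
\[
\Gamma_N\le2^{-N(N-1)}\prod_{i=1}^N\frac1{(i/2)_N}\;\prod_{n=0}^{N-1}\frac{n!\,(n+1)!\,\theta^{n+1}}{(1-\theta)^{2n+2}}\,.
\]
Up to errors $O(N\log N)$ we have
\[
\begin{aligned}
\sum_{n=0}^{N-1}\log\bigl(n!\,(n+1)!\bigr)&=N^2\Bigl(\log N-\frac32\Bigr),\\
\sum_{i=1}^N\log\,(i/2)_N&=N^2\Bigl(\log N+\int_0^1\!\!\int_0^1\log\Bigl(\frac x2+y\Bigr)dx\,dy\Bigr).
\end{aligned}
\]
The double integral equals $\frac94\log3-2\log2-\frac32$, and $\frac12\log\theta=-\frac14\log|q|$. The lemma follows.
\end{proof}

The $p$-adic estimates need no assumption on $\Lambda$. For $0<\delta<1$ in $p^{\Q}\setminus p^{\Z}$ let $X_\delta$ be the set of points of $\Co_p$ whose distance from $\Z_p$ is $\delta$. This set is invariant under translation by $\Z_p$. It is a finite union of circles of radius $\delta$ with integer centres, and the corresponding open discs are disjoint and cover $\Z_p$.

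\begin{lemma}\label{products}
For every $m\ge0$ there is a number $\epsilon_m\ge|m!|_p$ such that
\[
\delta\,\epsilon_m\le\bigl|[s]_m\bigr|_p\le\epsilon_m\qquad\text{for all }s\in X_\delta\,.
\]
If $\delta m\le1$ then $\epsilon_m=|m!|_p$.
\end{lemma}

\begin{proof}
Let $\delta=p^{-d}$. Then
\[
v_p([s]_m)=\int_0^d\#\{0\le i<m:\;v_p(s-i)>t\}\,dt\,.
\]
For $t<d$ the condition on $i$ defines one residue class modulo $p^{\lfloor t\rfloor+1}$. So the integrand is $\lfloor m/p^{\lfloor t\rfloor+1}\rfloor$ or exceeds it by $1$. Define $\epsilon_m=p^{-\xi}$ with $\xi=\int_0^d\lfloor m/p^{\lfloor t\rfloor+1}\rfloor\,dt$. By Legendre's formula $\xi\le v_p(m!)$, with equality if $p^d\ge m$.
\end{proof}

\begin{lemma}\label{two}
One has $\log|\Delta_N|_2\le-2N^2\log2+O(N\log N)$.
\end{lemma}

\begin{proof}
Take $p=2$ and $1/(2N)\le\delta\le1/N$, and let $x=s-\frac12$ lie in $X_\delta$. Then $|s-i|_2=2$ for all integers $i$, so that $|[s]_m|_2=2^m$. By Lemma~\ref{products} we have $|[x]_m|_2\ge\delta\,2^{-m}$. Since $16\mid q$,
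\[
|W_m(s)|_2\le16^{-m}\cdot4^m\cdot4^m\delta^{-2}=\delta^{-2}.
\]
Also $|r(s-m)|_2\le2/\delta$. In the variable $s$ the discs bounded by our circles contain all of $\frac12+\Z$ and no integers. So for $i,j<N$ Lemma~\ref{products} and~\eqref{cauchy} give
\[
\Bigl|\cL_m\Bigl(\frac{[x]_i[x]_j}{[s]_N}\Bigr)\Bigr|_2\le2\delta^{-2}\,2^{-N}|i!\,j!|_2\le8N^2\,2^{-N}|i!\,j!|_2\,.
\]
By Proposition~\ref{padic} the same bound holds for $\cL$. Hence
\[
|\Delta_N|_2\le(8N^2)^N\,2^{-N^2}\prod_{i<N}|i!|_2^2\,,
\]
and it remains to use $v_2(i!)=i+O(\log N)$.
\end{proof}

\begin{lemma}\label{small}
Let $p$ be an odd prime and $\lambda=v_p(q-1)$. Then
\[
\log|\Delta_N|_p\le\frac\lambda4\,N^2\log p+O\bigl(N\log(pN)\bigr).
\]
\end{lemma}

\begin{proof}
We first show that for $0\le n<N$ and $i\in\Z$
\begin{equation}\label{moments}
\bigl|\cL([s-i]_n)\bigr|_p\le(pN)^{O(1)}\,p^{\lambda n}\,|n!|_p\,.
\end{equation}

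Let $\lambda=0$ and take $1/(pN)\le\delta\le1/N$. Since $\frac12\in\Z_p$, Lemma~\ref{products} gives $|V_m|_p\le\delta^{-3}$ and $|[s-i]_n|_p\le|n!|_p$ on $X_\delta$. So~\eqref{moments} follows from~\eqref{cauchy} and Proposition~\ref{padic}.

Let $\lambda>0$. We reduce~\eqref{de} to an equation with constant coefficients. For an integer $\nu\ge0$ put $g_\nu(s)=(s)_\nu/s^\nu$. The coefficient of each power of $1/s$ in $g_\nu$ is an integer-valued polynomial in $\nu$. Setting $\nu=\frac12$ we therefore obtain a series $g_{1/2}\in1+s^{-1}\Z_p[[1/s]]$. The identity
\[
g_\nu(s+1)\Bigl(1+\frac1s\Bigr)^\nu=g_\nu(s)\Bigl(1+\frac\nu s\Bigr)
\]
is coefficientwise polynomial in $\nu$, so it holds for $\nu=\frac12$. Consequently $G=g_{1/2}^2/s$ is a unit of $\Z_p((1/s))$ with $G(s+1)=q\rho(s)G(s)$. The series $\Psi=G\Phi$ satisfies $q\Psi(s)-\Psi(s+1)=q\,G(s)r(s)$, whence
\[
\Psi=\sum_{k=0}^\infty\alpha_k\frac{d^k}{ds^k}(Gr)\,,\qquad\text{where}\quad\sum_{k=0}^\infty\alpha_ky^k=\frac q{q-\exp y}\,.
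\]
The series $p^{-\lambda}(q-\exp(p^\lambda y))$ is a unit of $\Z_p[[y]]$, so $|\alpha_k|_p\le p^{\lambda(k+1)}$. The operator $\frac1{k!}\frac{d^k}{ds^k}$ preserves $\Z_p((1/s))$ and lowers degrees by at least $k$, and $\deg(Gr)\le0$. Thus $\cL([s-i]_n)=\langle[s-i]_n\Psi/G\rangle$ is a $\Z_p$-linear combination of the numbers $k!\,\alpha_k$ with $k\le n+2$. Recall that $|\binom nk|_p\ge1/N$ for $0\le k\le n\le N$. For $k\le n$ this gives
\[
|k!|_p\le N\,\frac{|n!|_p}{|(n-k)!|_p}\le N\,p^{\lambda(n-k)}|n!|_p\,,
\]
while $|k!|_p\le|n!|_p$ for $k>n$. This proves~\eqref{moments}.

Now compute $\Delta_N$ in the bases $[s]_N/[s]_{i+1}$ and $[s]_j$. We get $\Delta_N=\pm\det(M_{ij})_{0\le i,j<N}$ with $M_{ij}=\cL([s]_j/[s]_{i+1})$. We claim that
\begin{equation}\label{entries}
|M_{ij}|_p\le(pN)^{O(1)}\,\Bigl|\frac{j!}{i!}\Bigr|_p\,p^{\lambda\max(0,\,j-i)}.
\end{equation}
For $j>i$ the argument of $\cL$ is $[s-i-1]_{j-i-1}$. We apply~\eqref{moments} together with $j!/i!=(j-i)\binom ji\,(j-i-1)!$. For $j\le i$ the argument is
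\[
\frac{j!}{i!}\binom ij\sum_{k=j}^i(-1)^{i-k}\binom{i-j}{k-j}\frac1{s-k}\,,
\]
and $\cL(1/(s-k))=\Phi_1k+\Phi_0-u_k$. Here $|\Phi_1k+\Phi_0|_p\le(q-1)^2$, and $|u_k|_p\le(2N)^3$ by~\eqref{uj}. So~\eqref{entries} holds in both cases.

The factors $j!/i!$ cancel in every term of the determinant. If a permutation $\tau$ of $\{0,\dots,N-1\}$ has $k$ indices with $\tau(i)>i$, then the sum of $\tau(i)-i$ over these indices is at most $k(N-k)\le N^2/4$. The lemma follows.
\end{proof}

In the last two lemmas $p$ is an odd prime with $p^2>2N$ which does not divide $q-1$. For $0\le\nu<p$ let $n_\nu$ be the number of integers $0\le j<N$ congruent to $\nu$ modulo $p$, and let
\[
k_\nu=\begin{cases}1,&\nu<p/2\,,\\3,&\nu>p/2\,.\end{cases}
\]
For such a $j$ one has $2v_p\bigl(\binom{2j}j\bigr)=k_\nu-1$. So~\eqref{Vj} and~\eqref{uj}, together with $p^2>2N$, give
\begin{equation}\label{nodes}
v_p(V_m(j))\ge-k_\nu\,,\qquad v_p(u_j)\ge-k_\nu\,,\qquad v_p\Bigl(\Res_{s=j}\frac1{[s]_N}\Bigr)=1-n_\nu\,.
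\end{equation}
The splitting of the determinant in the next proof follows \cite{Fau} and \cite[\S4]{Lai}.

\begin{lemma}\label{middle}
One has $v_p(\Delta_N)\ge-2N-p/4$.
\end{lemma}

\begin{proof}
Write $\cL_m=\sum_\nu\cL_{m,\nu}$, where $\cL_{m,\nu}$ collects the residues at the points of $\frac12+\Z$ which are congruent to $\nu$ modulo $p$. Put $d_\nu=n_\nu+k_\nu$. We claim that for all $h\ge0$
\begin{equation}\label{local}
v_p\Bigl(\cL_{m,\nu}\Bigl(\frac{(s-\nu)^h}{[s]_N}\Bigr)\Bigr)\ge h+1-d_\nu\,.
\end{equation}
Consider a circle $|s-\nu|_p=\delta$ with $1/p<\delta<1$. For $y\in\Z_p$ the value of $|s-y|_p$ on it is $\delta$ if $y\equiv\nu$ and $1$ otherwise. The factors of size $\delta$ in $[s]_m$ correspond to the indices $0\le i<m$ with $i\equiv\nu$. Those in $[s-\frac12]_m$ correspond to $i\equiv\nu+\frac{p-1}2$. The two counts differ by at most $1$. If $\nu<p/2$ the second does not exceed the first, because $\nu<\nu+\frac{p-1}2<p$. Since $|r(s-m)|_p\le1/\delta$, we get $|V_m|_p\le\delta^{-k_\nu}$ on the circle.

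Apply~\eqref{cauchy} and let $\delta\to1/p$. We find that the sum of the residues of $(s-\nu)^hV_m/[s]_N$ over all its poles congruent to $\nu$ has valuation at least $h+1-d_\nu$. By~\eqref{nodes} the residue at each integer pole in this class satisfies the same bound. Subtracting these residues gives~\eqref{local}.

By Proposition~\ref{padic} it suffices to prove the lemma with $\cL$ replaced by a finite sum $\sum\gamma_m\cL_m$ with $p$-integral coefficients. The Hankel matrix is then $\sum_\nu S_\nu^{\,t}K_\nu S_\nu$. Here $S_\nu$ is the integer matrix which expresses the powers of $s$ in terms of the powers of $s-\nu$, and by~\eqref{local} the $(i,j)$ entry of $K_\nu$ has valuation at least $i+j+1-d_\nu$. A minor of $K_\nu$ of size $t$ thus has valuation at least
\[
t(t-1)+t(1-d_\nu)=t(t-d_\nu)\,.
\]
By the Cauchy--Binet formula our determinant is an integer combination of the $N\times N$ minors of the block diagonal matrix with blocks $K_\nu$. Hence its valuation is at least the minimum of $\sum_\nu t_\nu(t_\nu-d_\nu)$ subject to $\sum t_\nu=N$.

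We have $\sum d_\nu=N+2p-1$. The $d_\nu$ lie in an interval of length $2$, because as $\nu$ increases $k_\nu$ goes up once by $2$ and $n_\nu$ goes down at most once by $1$. So their deviations $y_\nu$ from their mean satisfy $\sum y_\nu^2\le p$. With $x_\nu=t_\nu-N/p$ we obtain
\[
\sum_\nu t_\nu(t_\nu-d_\nu)=-\frac{N(2p-1)}p+\sum_\nu(x_\nu^2-x_\nu y_\nu)\ge-2N-\frac14\sum_\nu y_\nu^2\ge-2N-\frac p4\,.\qedhere
\]
\end{proof}

\begin{lemma}\label{large}
If moreover $p>2N/3$, then $v_p(\Delta_N)\ge-3\max(0,N-p/2)$.
\end{lemma}

\begin{proof}
The numbers $\langle s^{h}\Phi/[s]_N\rangle$ are $p$-integral. By~\eqref{Ldef} the Hankel matrix is therefore a $p$-integral matrix minus $\sum_{j<N}z_jJ_j$, where the $J_j$ are integer matrices of rank one and $z_j=u_j\Res_{s=j}1/[s]_N$. Its determinant is a polynomial with $p$-integral coefficients of degree at most one in each $z_j$. Hence
\[
v_p(\Delta_N)\ge\sum_{j<N}\min(0,v_p(z_j))\,.
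\]
We use~\eqref{nodes} and $N<3p/2$. If $j<p/2$ then $u_j$ is $p$-integral by~\eqref{uj}, so $v_p(z_j)\ge-1$ when $j+p<N$ and $v_p(z_j)\ge0$ otherwise. If $p/2<j<p$ then $j$ is alone in its residue class, and $v_p(z_j)\ge-3$. If $p\le j<N$ then $j-p<p/2$, and $v_p(z_j)\ge-2$. Counting each $j\ge p$ together with $j-p$, we lose at most $3$ for each integer $j$ with $p/2<j<N$.
\end{proof}

\section{The L-value and the Periods}\label{sec:L}

We return to $q=16$ and to the curves of conductor $15$. By Proposition~\ref{ident},
\[
n_0L(E,2)+n_1\pi\omega+n_2\pi\eta=\frac{\pi^2}{60}\bigl(4n_0F_0+15(n_1+n_2)F_1-450\,n_2F_2\bigr).
\]
The coefficients on the right vanish simultaneously only when $n_0=n_1=n_2=0$, and they are at most $450\max|n_i|$ in absolute value. So the Theorem of the introduction follows from Theorem~\ref{Thm}. We record two consequences in which the integrals~\eqref{periods} do not appear.

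\begin{corollary}
Let $E$ have conductor $15$, and let $D<0$ be a fundamental discriminant prime to $15$ with $L(E,\chi_D,1)\ne0$. Then the numbers
\[
\frac{L(E,2)}{\pi\sqrt{|D|}\,L(E,\chi_D,1)}\qquad\text{and}\qquad\mm\Bigl(1+x+\frac1x+y+\frac1y\Bigr)\cdot\operatorname{AGM}(3,5)
\]
are irrational, with irrationality exponent at most $144$.
\end{corollary}

\begin{proof}
Both numbers are nonzero rational multiples of $L(E,2)/(\pi\omega)$. For the first one this follows from~\eqref{crit}. For the second one it follows from~\eqref{RZ} and Gauss's formula for the arithmetic-geometric mean, which gives
\[
\omega=\frac{\pi}{\operatorname{AGM}(4,\sqrt{15})}=\frac{\pi}{\operatorname{AGM}(3,5)}\,.
\]
Now apply the Theorem with $n_2=0$.
\end{proof}

It is essential for our argument that the linear form $\Lambda$ has no constant term. To exclude a nonzero rational value of $\Lambda$ one would have to replace $u_j$ by $u_j+\Lambda/w_j$ in~\eqref{Ldef}. These numbers are no longer the values~\eqref{terminate} of the backward series, and the proof of Lemma~\ref{two} does not apply to them. The irrationality of the Mahler measure~\eqref{RZ} itself is therefore left open.

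\end{document}
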